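\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Ob}{\mathcal{O}}

\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{rem}{Remark}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}\ }

\title{Sharp lower bound on the number of resonances for a class of trapping obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N(r)$ count the Dirichlet scattering resonances of modulus at most $r$ of a smooth obstacle in $\R^3$. Melrose proved that $N(r)=O(r^3)$, while the general lower bound, due to Lax and Phillips, has order $r^2$. We show that $N(r)\geq cr^3$ for all large $r$ if the boundary faces away from some point, except inside narrow crevices where it may be arbitrary. This covers two strictly convex bodies placed close to each other, and Helmholtz resonators with any cavity behind a narrow funnel. No symmetry, genericity or stable ray is needed. Our lower bound for the logarithmic density of the resonances depends only on the volume of the obstacle.
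\end{abstract}

\maketitle

\section{Introduction}

\subsection{A lower bound of Weyl order}

\para{Resonances of an obstacle.}
By an \emph{obstacle} we mean a nonempty bounded open set $\Ob\subset\R^3$ with smooth boundary $\Gamma$, such that
$$\Omega=\R^3\setminus\overline{\Ob}$$
is connected. It may have several components. We write $\nu$ for the unit normal to $\Gamma$ pointing into $\Omega$, and $\Delta_\Omega$ for the Dirichlet Laplacian. The resolvent
$$(-\Delta_\Omega-\lambda^2)^{-1}:L^2_{\rm comp}(\Omega)\to L^2_{\rm loc}(\Omega),\qquad \im\lambda>0,$$
has a meromorphic extension to $\C$ (see \cite[Chapter 4]{DZ19}). Its poles lie in $\{\im\lambda<0\}$ and are called \emph{resonances}. We denote by $\mathcal R$ the set of resonances, repeated according to multiplicity, and we study
$$N(r)=\#\{\lambda\in\mathcal R\ ;\ |\lambda|\leq r\}.$$

\para{Upper and lower bounds.}
The estimates known for all obstacles differ by one power of $r$.

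\begin{thm}[\cite{LP69}, \cite{Me84}]\label{thm_old}
For every obstacle there are $c,C>0$ such that, for all large $r$,
$$cr^2\leq N(r)\leq Cr^3.$$
\end{thm}

The upper bound has the order of the Weyl law in a bounded domain. It is a long-standing problem to decide whether it is always attained. We prove that it is in a basic trapping geometry, that of two convex bodies, provided that they are close.

\begin{thm}\label{thm_two}
Let $\Ob_1,\Ob_2\subset \R^3$ be disjoint, bounded, strictly convex open sets with smooth boundaries, whose closures touch. Let $e$ be the outward unit normal of $\Ob_1$ at the contact point. There is $d_0>0$ such that, for every $d\in\,]0,d_0[$, the obstacle $\Ob_1\cup(\Ob_2+de)$ satisfies
$$cr^3\leq N(r)\leq Cr^3$$
for some $c,C>0$ and all large $r$.
\end{thm}

\begin{rem}
Strict convexity only means here that the boundary contains no segment. Theorem \ref{thm_two} is a special case of Theorem \ref{thm_main} below. We do not solve the problem for all obstacles. In particular, our method says nothing about two convex bodies that are far apart.
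\end{rem}

\para{More on lower bounds for obstacles.}
For a ball, separation of variables gives $N(r)\sim cr^3$, see \cite{St06}. The other lower bounds of order $r^3$ that we know of in the literature count resonances near the real axis and require strong trapping. They come from large singularities of the wave trace \cite{SZ93}, or from the quasimodes attached to an elliptic periodic ray \cite{St99}. Between two bodies of positive curvature there is a single trapped ray, which is hyperbolic. It produces the strings of resonances described by Ikawa \cite{Ik83} and G\'erard \cite{Ge88}, which account for $O(r)$ resonances in each horizontal strip.

The work closest to ours is that of Lax and Phillips \cite{LP69}, extended to other boundary conditions by Beale \cite{Be74}. They found their $cr^2$ resonances on the imaginary axis. They used the fact that the scattering matrix there differs from the identity by a positive operator composed with the antipodal map. For star-shaped obstacles they also showed that the relevant eigenvalues are monotone in the frequency. We borrow both ideas. Our main point is that, at high frequency, a quantitative form of this monotonicity survives in the presence of trapping.

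\para{Related results for potentials and in even dimensions.}
Vasy \cite{Va97} adapted the method of Lax and Phillips to negative potentials. The idea of deducing the maximal order of growth of $N(r)$ from the size of the scattering determinant on the imaginary axis is due to Christiansen \cite{Ch05}. It gives sharp results for generic potentials, see \cite{CH05}, \cite{DV14} and the recent paper \cite{Cu26}. In even dimensions it applies to every obstacle \cite{Ch17}, because the relevant eigenvalues are then purely imaginary and no factor of the determinant can be small. In odd dimensions they are real, and the difficulty is to control the small factors. We refer to \cite{Zw17} for a survey.

\subsection{Statement of the main theorem}

\subsubsection{Sheltered points}
Fix $R>0$ such that $\overline{\Ob}\subset B(0,R)$, and $\delta>0$ such that $\Ob$ contains a ball of radius $\delta$. Set
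\begin{equation}\label{eq_Lambda}
\Ob_\delta=\bigcup_{B(z,\delta)\subset\Ob}B(z,\delta),\qquad \Lambda=\frac{9R}{\delta}.
\end{equation}

\begin{defi}\label{def_shelter}
A point $x\in\Gamma$ is \emph{sheltered} if it belongs to a bounded open set $G\subset \R^3$ such that
$$\Lambda\dist(y,\Ob_\delta)<|y-x|\qquad\text{for all }y\in\partial G.$$
\end{defi}

Thus every path from a sheltered point to infinity has to go through a passage which is narrow compared with its distance to that point.

\para{Assumption of Theorem \ref{thm_main}.}
We assume that, for some choice of the origin and of $R$ and $\delta$,
\begin{equation}\label{hyp}\tag{H}
\text{every point $x\in\Gamma$ with $x\cdot\nu(x)\leq0$ is sheltered.}
\end{equation}

\begin{thm}\label{thm_main}
Let $\Ob$ be an obstacle satisfying \eqref{hyp}. There is $C>0$ such that, for all $1\leq r_1\leq r_2$,
\begin{equation}\label{eq_main}
\sum_{\substack{\lambda\in\mathcal R,\ r_1\leq|\lambda|\leq r_2\\ \im\lambda<-|\lambda|/2}}\frac1{|\lambda|^3}\ \geq\ \frac{\Vol(\Ob)}{\pi^2}\,\log\frac{r_2}{r_1}-C.
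\end{equation}
In particular, there is $c>0$ such that $N(r)\geq cr^3$ for all large $r$.
\end{thm}

\begin{rem}
If $k_j^2$ are the Dirichlet eigenvalues of the interior of $\Ob$, the Weyl law shows that the sum of $|k|^{-3}$ over the numbers $k=\pm k_j$ with $|k|\leq r$ is asymptotic to $\pi^{-2}\Vol(\Ob)\log r$. So, in logarithmic density, the resonances are at least as numerous as the interior eigenfrequencies. The resonances counted in \eqref{eq_main} lie far from the real axis.
\end{rem}

\subsubsection{Application to Helmholtz resonators}
Condition \eqref{hyp} puts no restriction on the part of the obstacle that lies behind a narrow opening. Here is an explicit statement.

\begin{thm}\label{thm_res}
Let $e\in\Sp$ and let $\Ob$ be an obstacle with $\overline\Ob\subset B(0,4)$. Assume that
\begin{enumerate}
\item[(i)] $\Ob$ contains the set $\{x\ ;\ 3/2<|x|<5/2,\ \angle(x,e)>1/200\}$;
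\item[(ii)] $x\cdot\nu(x)>0$ for all $x\in\Gamma$ with $|x|\geq1$.
\end{enumerate}
Then \eqref{eq_main} holds, and $cr^3\leq N(r)\leq Cr^3$ for some $c,C>0$ and all large $r$.
\end{thm}

For examples, take a smooth function $F:\Sp\to[1/2,3]$ with $F(e)=1/2$ and $F(\omega)=3$ when $\angle(\omega,e)\geq1/200$. The body $\{\rho\omega\ ;\ 0\leq\rho<F(\omega)\}$ is a ball with a funnel cut into it. It can be changed at will inside the unit ball, as long as the result is an obstacle. One may dig a cavity of any shape and topology, and place other obstacles in it.

\subsubsection{Sketch of proof of Theorem \ref{thm_main}}
The resonances are the conjugates of the zeros of the scattering determinant $s(\lambda)$. On the real axis, $s$ oscillates like $e^{-ia\lambda^3}$ with $a=\Vol(\Ob)/3\pi$. If $s$ had few zeros, it would resemble this function in the whole upper half-plane, and $|s(i\sigma)|$ would be about $e^{-a\sigma^3}$. So it is enough to show that $s$ is not that small on the imaginary axis.

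There $s(i\sigma)=\prod(1+\mu(\sigma))$ with real numbers $\mu(\sigma)$, of which $O(\sigma^2)$ are not negligible. We have to prevent them from lingering near $-1$. A Rellich identity gives
$$\frac{\mu'}{\mu}=\frac1\sigma\int_\Gamma(x\cdot\nu)\,\varphi^2\,dS,$$
where $\varphi$ is the normalized source induced on $\Gamma$ by the eigenvector. For a trapping obstacle the weight $x\cdot\nu$ is not positive. We deal with this in three steps.
\begin{itemize}
\item If $|\mu|\geq1/2$, the eigenvalue equation forces the incident wave to have degree $O(\sigma)$ in spherical harmonics, up to a harmless tail. It then grows at most like $\exp(\Lambda\sigma\dist(\cdot,\Ob_\delta))$ away from the obstacle.
\item At a sheltered point, the maximum principle gives enough decay to compensate for this growth. So the incident wave is polynomially bounded there.
\item The total wave is then polynomially bounded too, and it vanishes on $\Gamma$. At a large imaginary frequency this forces $\varphi=O(\sigma^{-\infty})$ near the point.
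\end{itemize}
Hence the eigenvalues that matter do not feel the part of $\Gamma$ where $x\cdot\nu\leq0$, and they cross $-1$ at a speed bounded from below.

\para{Plan of the paper.}
Sections \ref{sec_scat} and \ref{sec_entire} contain preliminaries on the scattering matrix and on entire solutions of $\Delta u=\sigma^2u$. In Section \ref{sec_main} we derive Theorem \ref{thm_main} from the key Proposition \ref{prop_key}, which is proved in Section \ref{sec_key}. Theorems \ref{thm_two} and \ref{thm_res} are proved in Section \ref{sec_appl}.

\para{Notations.}
The positive constants $c,C$ may change from line to line. They may depend on $\Ob$, $R$, $\delta$ and on fixed cut-off functions, but never on the frequency. We write $\log^-t=\max(-\log t,0)$. We fix $\chi\in C_c^\infty(B(0,2R);[0,1])$ equal to $1$ on $B(0,R)$. For real functions in $H^1(\R^3)$ and $\sigma\geq1$ we set
$$\langle w_1,w_2\rangle_\sigma=\int_{\R^3}\big(\nabla w_1\cdot\nabla w_2+\sigma^2w_1w_2\big)\,dx,\qquad\|w\|_\sigma^2=\langle w,w\rangle_\sigma .$$
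Brackets and norms without subscript refer to $L^2(\Sp)$.

\section{Scattering preliminaries}\label{sec_scat}

\subsection{The scattering determinant}
Let $\im\lambda>0$ and $f\in L^2(\Sp)$. The incident wave is
$$u_f(x)=\int_{\Sp}e^{-i\lambda x\cdot\theta}f(\theta)\,d\theta .$$
Let $w_f\in H^1(\R^3)$ be the function which equals $u_f$ on $\Ob$ and solves $(\Delta+\lambda^2)w_f=0$ in $\Omega$. It is smooth up to $\Gamma$ from both sides, and it decays exponentially together with its derivatives. The total wave $u_f-w_f$ vanishes on $\Gamma$. We set
$$\varphi_f=\partial_\nu(u_f-w_f)|_\Gamma ,$$
the derivative being taken from $\Omega$. Then $w_f$ is the single layer potential with density $\varphi_f$. Reading off its far field gives the usual expression of the scattering matrix,
\begin{equation}\label{eq_S}
S(\lambda)f(\theta)=f(\theta)+\frac{\lambda}{8\pi^2i}\int_\Gamma e^{i\lambda y\cdot\theta}\varphi_f(y)\,dS(y).
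\end{equation}
The operator $S(\lambda)-I$ is of trace class and holomorphic in $\{\im\lambda>0\}$. We set $s(\lambda)=\det S(\lambda)$.

The next proposition collects the results that we take from scattering theory. For (1) and (2), see \cite{LP67}, \cite{Zw97} and \cite{PZ99}. Item (3) is the theorem of \cite{Me88}.

\begin{prop}\label{prop_known}
Let $\Ob$ be an obstacle.
\begin{enumerate}
\item The function $s$ extends to $\C$ as a quotient of two entire functions of finite order. It has no pole in $\{\im\lambda\geq0\}$, it satisfies $s(-\bar\lambda)=\overline{s(\lambda)}$, and $|s|=1$ on $\R$.
\item The zeros of $s$ in $\{\im\lambda>0\}$ are the complex conjugates of the resonances, with the same multiplicities.
\item If $s(t)=e^{-i\vartheta(t)}$ for $t\in\R$, with $\vartheta$ real and continuous, then
$$\vartheta(t)=\frac{\Vol(\Ob)}{3\pi}\,t^3+O(t^2),\qquad t\to+\infty .$$
\end{enumerate}
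\end{prop}

The sign in (3) matters below. With the convention \eqref{eq_S}, the scattering matrix of the ball $B(0,\rho)$ acts on constant functions as multiplication by $e^{-2i\rho\lambda}$.

We also need a standard growth estimate, whose proof is recalled in Appendix \ref{app}.

\begin{lem}\label{lem_upper}
For $\im\lambda\geq0$ we have $\log|s(\lambda)|\leq C(1+|\lambda|)^3$.
\end{lem}

\subsection{The imaginary axis}
Let $\lambda=i\sigma$ with $\sigma\geq1$. All the operators involved are then real, and we take $f$ real. We have
$$u_f(x)=\int_{\Sp}e^{\sigma x\cdot\theta}f(\theta)\,d\theta,\qquad\Delta u_f=\sigma^2u_f .$$
Green's formula in $\Ob$ and in $\Omega$ gives
\begin{equation}\label{eq_weak}
\langle w_f,\psi\rangle_\sigma=\int_\Gamma\varphi_f\,\psi\,dS\qquad\text{for all }\psi\in H^1(\R^3).
\end{equation}
Let $Jf(\theta)=f(-\theta)$. By \eqref{eq_S},
\begin{equation}\label{eq_K}
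S(i\sigma)=I+JK(\sigma),\qquad K(\sigma)f(\theta)=\frac{\sigma}{8\pi^2}\int_\Gamma e^{\sigma y\cdot\theta}\varphi_f(y)\,dS(y).
\end{equation}
Since $u_g=w_g$ on $\Gamma$, \eqref{eq_weak} yields
\begin{equation}\label{eq_form}
\langle K(\sigma)f,g\rangle=\frac{\sigma}{8\pi^2}\langle w_f,w_g\rangle_\sigma .
\end{equation}
So $K=K(\sigma)$ is self-adjoint and nonnegative, as observed in \cite{LP69}.

The nonzero eigenvalues of $JK$ are those of the self-adjoint operator $A=K^{1/2}JK^{1/2}$, with the same multiplicities. In particular they are real. They are also semisimple: we have $K^{1/2}(JK)=AK^{1/2}$, and $K^{1/2}$ is injective on the generalized eigenspace of each nonzero eigenvalue of $JK$.

We list the negative eigenvalues as
$$-m_1(\sigma)\leq-m_2(\sigma)\leq\dots,$$
completing the list with zeros if it is finite. The operator $A$ is norm continuous in $\sigma$, so each $m_j$ is continuous. The positive eigenvalues contribute factors larger than $1$ to the determinant, hence
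\begin{equation}\label{eq_prod}
\log^-|s(i\sigma)|\leq\sum_{j\geq1}\log^-|1-m_j(\sigma)| .
\end{equation}

\section{Preliminaries on entire solutions}\label{sec_entire}

\subsection{Spherical harmonics}
The modified spherical Bessel functions are given by
$$i_l(t)=\frac{(t/2)^l}{2\,l!}\int_{-1}^1\cosh(t\tau)\,(1-\tau^2)^l\,d\tau .$$
This formula shows that $i_l$ is increasing on $[0,\infty[$ and that, for $0<t\leq t'$,
\begin{equation}\label{eq_bessel}
i_l(t')\leq\Big(\frac{t'}{t}\Big)^le^{t'-t}\,i_l(t),\qquad\quad i_l(t)\leq\frac{(t/2)^l}{l!}\,e^t\leq2^{-l}e^{2t}.
\end{equation}
Moreover
\begin{equation}\label{eq_i0}
i_0(t)=\frac{\sinh t}{t}\geq\frac{e^t}{2(1+t)}\qquad\text{for } t\geq0 .
\end{equation}

Let $z\in\R^3$ and $g(\theta)=e^{\sigma z\cdot\theta}f(\theta)$. Write $g=\sum_lg_l$, where $g_l$ is a spherical harmonic of degree $l$. The Funk--Hecke formula gives
\begin{equation}\label{eq_exp}
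u_f(z+\rho\omega)=4\pi\sum_{l\geq0}i_l(\sigma\rho)\,g_l(\omega),\qquad\rho\geq0,\ \omega\in\Sp .
\end{equation}
Recall that $\|g_l\|_{L^\infty}\leq(2l+1)^{1/2}\|g_l\|$, and that the harmonics of degree less than $l$ span a space of dimension $l^2$.

\subsection{Number of significant eigenvalues}
If $u$ is real and $\Delta u=\sigma^2u$ on $\R^3$, an integration by parts gives
\begin{equation}\label{eq_cacc}
\|\chi u\|_\sigma^2=\int|\nabla\chi|^2u^2\,dx\leq C\|u\|^2_{L^2(B(0,2R))}.
\end{equation}

\begin{lem}\label{lem_count}
There is $C_0>0$ such that, for all $\sigma\geq1$,
$$m_j(\sigma)\leq\frac14\ \text{ for }j>C_0\sigma^2,\qquad\quad\sum_{j\geq1}\min(m_j(\sigma),1)\leq C_0\sigma^2 .$$
\end{lem}

\begin{proof}
The function $w_f$ minimizes $\|\cdot\|_\sigma$ among the $H^1$ functions equal to $u_f$ on $\Ob$. So \eqref{eq_form} and \eqref{eq_cacc} give $\langle Kf,f\rangle\leq C\sigma\|u_f\|^2_{L^2(B(0,2R))}$. Suppose that $f$ is orthogonal to the harmonics of degree less than $l$. Then \eqref{eq_exp} with $z=0$ and \eqref{eq_bessel} yield
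$$\langle Kf,f\rangle\leq C\sigma\,4^{-l}e^{8R\sigma}\|f\|^2 .$$
Since $-A\leq K$, the min-max principle gives $m_j\leq C\sigma4^{-l}e^{8R\sigma}$ for $j>l^2$. Hence there is an integer $l_0\leq C\sigma$ such that $m_j\leq4^{l_0-l-1}$ whenever $l\geq l_0$ and $j>l^2$. This proves the first claim. The sum in the second claim is at most
$$l_0^2+\sum_{l\geq l_0}(2l+1)4^{l_0-l-1}\leq C\sigma^2. \qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

In this section and the next one, $\Ob$ satisfies \eqref{hyp}.

\subsection{Application of a Carleman formula}
The theorem follows from the next estimate, which is proved in Section \ref{sub_axis}.

\begin{prop}\label{prop_axis}
There is $\sigma_0\geq1$ such that, for all $T\geq\sigma_0$,
$$\int_T^{2T}\log^-|s(i\sigma)|\,d\sigma\leq CT^3 .$$
\end{prop}

For comparison, the same integral has order $T^4$ for the zero-free function $e^{-ia\lambda^3}$ with $a>0$. To turn this discrepancy into zeros we use a variant of the formulas of Jensen and Carleman, in the spirit of Lindel\"of's theorem on functions of integer order (see \cite{Le80}).

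\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $v=\log|s|$ and let $(z_j)$ be the zeros of $s$ in the upper half-plane. There we have $\Delta v=2\pi\sum_j\delta_{z_j}$. On the real axis $v=0$, and by the Cauchy--Riemann equations the upward derivative of $v$ is $\vartheta'$.

\smallskip
\emph{Step 1: an $L^1$ bound.}
The function $M(\rho)=\int_0^\pi v(\rho e^{i\alpha})\,d\alpha$ is continuous. If $\rho$ is not the modulus of a zero, the divergence theorem in the half-disc gives
$$\rho M'(\rho)=2\pi N(\rho)+\vartheta(\rho)-\vartheta(-\rho).$$
By Proposition \ref{prop_known}, $\vartheta-\vartheta(0)$ is odd and the right-hand side is positive for large $\rho$. So $M$ is bounded from below on $[1,\infty[$. Since $|v|=2\max(v,0)-v$, Lemma \ref{lem_upper} gives
\begin{equation}\label{eq_L1}
\int_0^\pi|v(\rho e^{i\alpha})|\,d\alpha\leq C\rho^3,\qquad\rho\geq1 .
\end{equation}

\smallskip
\emph{Step 2: Green's formula in a quadrant.}
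The terms of the sum in \eqref{eq_main} are positive. After enlarging $C$, we may therefore assume that $r_1\geq\sigma_0$ and $r_2\geq4r_1$. Choose a smooth function $\eta:\R\to[0,1]$, supported in $[r_1,r_2]$ and equal to $1$ on $[2r_1,r_2/2]$, such that $|t\eta'(t)|+|t^2\eta''(t)|$ is bounded by an absolute constant. In the quadrant $Q=\{\re\lambda>0,\ \im\lambda>0\}$, set
$$\Phi(\rho e^{i\alpha})=-\eta(\rho)\,\rho^{-3}\cos3\alpha .$$
On the real half-axis, $\Phi(t)=-\eta(t)t^{-3}$ and the outer normal derivative of $v$ is $-\vartheta'(t)$. On the imaginary half-axis, $\Phi$ vanishes and its outer normal derivative at $i\sigma$ is $-3\eta(\sigma)\sigma^{-4}$. Green's formula thus reads
\begin{equation}\label{eq_green}
2\pi\sum_{z_j\in Q}\Phi(z_j)=\int_0^\infty\eta(t)\frac{\vartheta'(t)}{t^3}\,dt+3\int_0^\infty\eta(\sigma)\frac{v(i\sigma)}{\sigma^4}\,d\sigma+\int_Qv\,\Delta\Phi .
\end{equation}
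Zeros on the imaginary axis do not contribute. Indeed $\Phi$ vanishes there, so removing a half-disc of radius $\varepsilon$ around such a zero creates a boundary term of size $O(\varepsilon|\log\varepsilon|)$.

We now estimate the three terms on the right, with constants independent of $r_1$ and $r_2$. By Proposition \ref{prop_known}(3), after integrating the remainder by parts, the first term equals
$$\frac{\Vol(\Ob)}{\pi}\int_0^\infty\eta(t)\frac{dt}{t}+O\Big(\int_1^\infty\frac{dt}{t^2}\Big)=\frac{\Vol(\Ob)}{\pi}\log\frac{r_2}{r_1}+O(1).$$
By Proposition \ref{prop_axis}, applied with $T=2^kr_1$, the second term is at least
$$-C\sum_{k\geq0}(2^kr_1)^{-1}\geq-C .$$
Finally, $\rho^{-3}\cos3\alpha$ is harmonic. So $\Delta\Phi$ is $O(\rho^{-5})$ and is supported where $\rho\in[r_1,2r_1]\cup[r_2/2,r_2]$. By \eqref{eq_L1}, the third term is $O(1)$. Altogether,
$$\sum_{z_j\in Q}\Phi(z_j)\geq\frac{\Vol(\Ob)}{2\pi^2}\log\frac{r_2}{r_1}-C .$$

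\smallskip
\emph{Step 3: conclusion.}
For $z\in Q$ we have $\Phi(z)\leq|z|^{-3}$. Moreover $\Phi(z)>0$ only if $r_1\leq|z|\leq r_2$ and $\arg z>\pi/6$, and the last condition means that $\im z>|z|/2$. The zeros are symmetric with respect to the imaginary axis, and their conjugates are the resonances. Adding the contributions of the two quadrants, we get \eqref{eq_main}.

Now choose $D>1$ so large that the right-hand side of \eqref{eq_main} is at least $1$ when $r_2/r_1=D$. For $r\geq D$, take $r_1=r/D$ and $r_2=r$. The left-hand side is at most $N(r)(r/D)^{-3}$, so $N(r)\geq D^{-3}r^3$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_axis}}\label{sub_axis}
The geometric assumption enters only through the following proposition, which is proved in Section \ref{sec_key}. A prime denotes the derivative with respect to $\sigma$.

\begin{prop}\label{prop_key}
There are $\sigma_0\geq1$ and $c_0>0$ with the following property. If $\sigma\geq\sigma_0$ and $f\in L^2(\Sp;\R)$ satisfies $JK(\sigma)f=\mu f$ with $|\mu|\geq1/2$, then
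$$\langle K'(\sigma)f,f\rangle\geq c_0\langle K(\sigma)f,f\rangle .$$
\end{prop}

We use it to bound the speed of the eigenvalues from below. Fix $j$. The family of compact operators $JK(\sigma)$ is analytic, and for real $\sigma$ its nonzero eigenvalues are real and semisimple. We apply analytic perturbation theory \cite[II.1 and VII.1.3]{Ka76}. It shows that, on the open set $\{m_j>0\}$ and away from a locally finite subset of it, $m_j$ is analytic and locally has a real eigenvector $f=f(\sigma)\neq0$ depending analytically on $\sigma$.

Write $\mu=-m_j$, so that $Kf=\mu Jf$. We differentiate this equation and take the scalar product with $f$. The terms containing $f'$ cancel because $K-\mu J$ is self-adjoint, and we are left with
$$\langle K'f,f\rangle=\mu'\langle Jf,f\rangle=\frac{m_j'}{m_j}\langle Kf,f\rangle .$$
Here $\langle Kf,f\rangle>0$, since $K\geq0$ and $Kf\neq0$. By Proposition \ref{prop_key},
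\begin{equation}\label{eq_speed}
m_j'\geq c_0m_j\geq\frac{c_0}{2}\quad\text{on }I_j=\{\sigma>\sigma_0\ ;\ m_j(\sigma)>1/2\},
\end{equation}
except at isolated points.

As $m_j$ is continuous, it increases on each component of $I_j$. So no component has a finite right endpoint, and $I_j$ is either empty or a half-line. By \eqref{eq_speed} and the change of variable $t=m_j(\sigma)$,
\begin{equation}\label{eq_cross}
\int_{I_j}\log^-|1-m_j(\sigma)|\,d\sigma\leq\frac2{c_0}\int_{1/2}^2\log^-|1-t|\,dt\leq C,
\end{equation}
uniformly in $j$.

Let $T\geq\sigma_0$. By Lemma \ref{lem_count}, at most $4C_0T^2$ of the sets $I_j$ meet $[T,2T]$. When $m_j\leq1/2$ we have $\log^-|1-m_j|\leq2m_j$. Hence \eqref{eq_prod}, \eqref{eq_cross} and Lemma \ref{lem_count} give
$$\int_T^{2T}\log^-|s(i\sigma)|\,d\sigma\leq CT^2+2\int_T^{2T}\sum_j\min(m_j(\sigma),1)\,d\sigma\leq CT^3 .$$
Proposition \ref{prop_axis} follows. \qed

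\section{Proof of Proposition \ref{prop_key}}\label{sec_key}

We write $u,w,\varphi$ for $u_f,w_f,\varphi_f$.

\subsection{Derivative with respect to the frequency}
The first lemma is an identity of Rellich type. It holds for every obstacle.

\begin{lem}\label{lem_rellich}
For every $f\in L^2(\Sp;\R)$ and $\sigma\geq1$,
$$\langle K'(\sigma)f,f\rangle=\frac1{8\pi^2}\int_\Gamma(x\cdot\nu)\,\varphi^2\,dS .$$
\end{lem}

\begin{proof}
Keep $f$ fixed and let $E(\sigma)=\|w\|_\sigma^2$. By \eqref{eq_form}, we have to compute $(\sigma E)'$. In $\Omega$ we have
$$w=\chi u+(-\Delta_\Omega+\sigma^2)^{-1}[\Delta,\chi]u ,$$
so $w$ is a smooth function of $\sigma$ with values in $H^1(\R^3)$. On $\Gamma$ we have $\sigma\partial_\sigma w=\sigma\partial_\sigma u=x\cdot\nabla u$. Using \eqref{eq_weak} with $\psi=\partial_\sigma w$, we obtain
\begin{equation}\label{eq_dE}
(\sigma E)'=E+2\sigma^2\int_{\R^3}w^2\,dx+2\int_\Gamma\varphi\;x\cdot\nabla u\,dS .
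\end{equation}

Consider the vector field
$$X=2(x\cdot\nabla w)\nabla w-\big(|\nabla w|^2+\sigma^2w^2\big)x .$$
Away from $\Gamma$ we have $\Delta w=\sigma^2w$, hence $\operatorname{div}X=-|\nabla w|^2-3\sigma^2w^2$. The function $w$ is continuous across $\Gamma$. The boundary value of its gradient is $\nabla u$ from $\Ob$, and $\nabla u-\varphi\nu$ from $\Omega$. So the boundary values $X_{\Ob}$ and $X_\Omega$ of $X$ satisfy
\begin{align*}
(X_{\Ob}-X_\Omega)\cdot\nu&=2\varphi\;x\cdot\nabla u+2(x\cdot\nu)\varphi(\partial_\nu u-\varphi)-(x\cdot\nu)(2\varphi\,\partial_\nu u-\varphi^2)\\
&=2\varphi\;x\cdot\nabla u-(x\cdot\nu)\varphi^2 .
\end{align*}
The divergence theorem in $\Ob$ and in $\Omega$ now gives
$$-E-2\sigma^2\int_{\R^3}w^2\,dx=\int_\Gamma\big(2\varphi\;x\cdot\nabla u-(x\cdot\nu)\varphi^2\big)\,dS .$$
Together with \eqref{eq_dE}, this yields $(\sigma E)'=\int_\Gamma(x\cdot\nu)\varphi^2\,dS$.
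\end{proof}

\subsection{Growth of the incident wave}
Until the end of the section, $\sigma\geq\max(1,2/\delta)$ and $f\neq0$ is real with $JKf=\mu f$, $|\mu|\geq1/2$. Since $Kf\neq0$, we can normalize $f$ by
\begin{equation}\label{eq_norm}
\|w\|_\sigma=1 .
\end{equation}
In particular $\|u\|_{L^2(\Ob)}\leq\|w\|_{L^2(\R^3)}\leq1$. All constants below are independent of $\sigma$, $\mu$ and $f$.

\begin{lem}\label{lem_growth}
For all $y\in\R^3$,
$$|u(y)|\leq C\sigma^2\exp\big(\Lambda\sigma\dist(y,\Ob_\delta)\big).$$
\end{lem}

\begin{proof}
We first bound $f$. By the eigenvalue equation, \eqref{eq_K} and \eqref{eq_weak},
$$f(\theta)=\frac{\sigma}{8\pi^2\mu}\int_\Gamma e^{-\sigma x\cdot\theta}\varphi(x)\,dS(x)=\frac{\sigma}{8\pi^2\mu}\big\langle w,\chi e^{-\sigma x\cdot\theta}\big\rangle_\sigma .$$
So \eqref{eq_cacc} and \eqref{eq_norm} give $|f|\leq C\sigma e^{2R\sigma}$. This is the only place where we use that $|\mu|\geq1/2$.

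Let $B(z,\delta)\subset\Ob$, so that $|z|\leq R$ and $\delta\leq R$. We expand $u$ around $z$ as in \eqref{eq_exp}. The bound on $f$ implies
\begin{equation}\label{eq_gl1}
\|g_l\|\leq C\sigma e^{3R\sigma}.
\end{equation}
Put $\rho_0=\delta-1/\sigma\geq\delta/2$. The integral of $u^2$ over the shell $\rho_0<|x-z|<\delta$ is at most $1$. By orthogonality, and because $i_l$ is increasing, we get a second bound:
\begin{equation}\label{eq_gl2}
i_l(\sigma\rho_0)\,\|g_l\|\leq C\sigma^{1/2}.
\end{equation}

Let $d=\dist(y,B(z,\delta))$. Since $|y-z|\leq\delta+d$,
$$|u(y)|\leq4\pi\sum_{l\geq0}(2l+1)^{1/2}\,i_l\big(\sigma(\delta+d)\big)\,\|g_l\| .$$
We split this sum at $l=8R\sigma$. For $l\leq8R\sigma$ we have
$$\Big(\frac{\delta+d}{\rho_0}\Big)^l\leq\Big(1+\frac d\delta\Big)^l\Big(1+\frac2{\sigma\delta}\Big)^l\leq Ce^{8R\sigma d/\delta}.$$
By the first inequality in \eqref{eq_bessel} and by \eqref{eq_gl2}, these terms add up to at most $C\sigma^2e^{(8R/\delta+1)\sigma d}$. For $l>8R\sigma$ we use the second inequality in \eqref{eq_bessel} and \eqref{eq_gl1}. As $8\log2>5$, these terms add up to at most
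$$C\sigma e^{5R\sigma}e^{2\sigma d}\sum_{l>8R\sigma}(2l+1)^{1/2}2^{-l}\leq C\sigma^2e^{2\sigma d}.$$
Both $8R/\delta+1$ and $2$ are at most $\Lambda$, so $|u(y)|\leq C\sigma^2e^{\Lambda\sigma d}$. The constant does not depend on $z$, and we take the infimum over all balls $B(z,\delta)\subset\Ob$.
\end{proof}

\subsection{The source near a sheltered point}

\begin{lem}\label{lem_shelter}
Let $x_0\in\Gamma$ be sheltered. There is $\varepsilon>0$, independent of $\sigma$ and $f$, such that for every $k\geq0$,
$$\|\varphi\|_{L^2(\Gamma\cap B(x_0,\varepsilon))}\leq C_k\sigma^{-k}.$$
\end{lem}

\begin{proof}
Let $G$ be given by Definition \ref{def_shelter}. Since $\partial G$ is compact, there is $\varepsilon>0$ such that $B(x_0,4\varepsilon)\subset G$ and
$$\Lambda\dist(y,\Ob_\delta)\leq|y-x|\qquad\text{for all }y\in\partial G,\ x\in B(x_0,4\varepsilon).$$

\emph{Step 1: the incident wave is polynomially bounded.}
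Fix $x\in B(x_0,4\varepsilon)$. By Lemma \ref{lem_growth}, by \eqref{eq_i0} and because $G$ is bounded,
$$|u(y)|\leq C\sigma^2e^{\sigma|y-x|}\leq C\sigma^3\,i_0(\sigma|y-x|),\qquad y\in\partial G .$$
Both $u$ and $y\mapsto i_0(\sigma|y-x|)$ are annihilated by $\Delta-\sigma^2$ on $\R^3$. By the maximum principle, the inequality $|u(y)|\leq C\sigma^3i_0(\sigma|y-x|)$ holds throughout $G$. Taking $y=x$, we find that $|u|\leq C\sigma^3$ on $B(x_0,4\varepsilon)$.

\smallskip
\emph{Step 2: the total wave is negligible.}
Let $U=u-w$ and $\Omega_t=\Omega\cap B(x_0,t)$. By Step 1 and \eqref{eq_norm},
$$\|U\|_{L^2(\Omega_{4\varepsilon})}\leq C\sigma^3 .$$
We have $\Delta U=\sigma^2U$ in $\Omega$ and $U=0$ on $\Gamma$. So for every real $\psi\in C_c^\infty(\R^3)$,
$$\int_\Omega\big(|\nabla(\psi U)|^2+\sigma^2\psi^2U^2\big)\,dx=\int_\Omega|\nabla\psi|^2U^2\,dx .$$
It follows that, for $t<t'$,
$$\|\nabla U\|_{L^2(\Omega_t)}+\sigma\|U\|_{L^2(\Omega_t)}\leq C_{t,t'}\|U\|_{L^2(\Omega_{t'})}.$$
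We iterate this inequality along finitely many radii between $4\varepsilon$ and $2\varepsilon$. Each step gains a factor $\sigma^{-1}$, so $\|U\|_{H^1(\Omega_{2\varepsilon})}=O(\sigma^{-k})$ for every $k$.

Now take $\psi\in C_c^\infty(B(x_0,2\varepsilon))$ equal to $1$ on $B(x_0,\varepsilon)$. Then $\psi U\in H^1_0(\Omega)$, and
$$\Delta(\psi U)=\sigma^2\psi U+2\nabla\psi\cdot\nabla U+U\Delta\psi$$
is $O(\sigma^{-k})$ in $L^2(\Omega)$ for every $k$. By elliptic regularity for the Dirichlet problem, the same holds for $\psi U$ in $H^2(\Omega)$. Since $\varphi=\partial_\nu U$, the trace theorem finishes the proof.
\end{proof}

\subsection{End of the proof}
We first check that $\varphi$ is large on $\Gamma$ as a whole. The trace inequality and \eqref{eq_norm} give
$$\|w\|^2_{L^2(\Gamma)}\leq C\|w\|_{L^2(\R^3)}\|w\|_{H^1(\R^3)}\leq C\sigma^{-1}.$$
By \eqref{eq_weak} we have $\int_\Gamma\varphi w\,dS=1$. The Cauchy--Schwarz inequality then yields
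\begin{equation}\label{eq_mass}
\|\varphi\|^2_{L^2(\Gamma)}\geq c\sigma .
\end{equation}

The set $\{x\in\Gamma\ ;\ x\cdot\nu(x)\leq0\}$ is compact, and by \eqref{hyp} all its points are sheltered. We cover it by finitely many of the balls given by Lemma \ref{lem_shelter}, and we call $\mathcal U$ their union. Then $\|\varphi\|_{L^2(\Gamma\cap\mathcal U)}\leq C$. On the compact set $\Gamma\setminus\mathcal U$ we have $x\cdot\nu\geq c_1$ for some $c_1>0$. Using \eqref{eq_mass}, we get
$$\int_\Gamma(x\cdot\nu)\varphi^2\,dS\geq c_1\|\varphi\|^2_{L^2(\Gamma)}-(c_1+R)\|\varphi\|^2_{L^2(\Gamma\cap\mathcal U)}\geq c_0\sigma$$
for some $c_0>0$, as soon as $\sigma$ is large enough. By Lemma \ref{lem_rellich}, \eqref{eq_form} and \eqref{eq_norm},
$$\langle K'f,f\rangle\geq\frac{c_0\sigma}{8\pi^2}=c_0\langle Kf,f\rangle .$$
This proves Proposition \ref{prop_key}, and with it Theorem \ref{thm_main}. \qed

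\section{Proof of the lower bounds for convex bodies and for resonators}\label{sec_appl}

In both cases the upper bound is given by Theorem \ref{thm_old}, and it remains to verify \eqref{hyp}.

\subsection{Proof of Theorem \ref{thm_two}}
Put the origin at the contact point. Up to a translation, the obstacle is
$$\Ob=\Big(\Ob_1-\frac d2e\Big)\cup\Big(\Ob_2+\frac d2e\Big).$$
Choose $R$ such that $\overline\Ob\subset B(0,R)$ for all $d\in\,]0,1]$. Choose $\delta>0$ such that $B(-\delta e,\delta)\subset\Ob_1$ and $B(\delta e,\delta)\subset\Ob_2$. Then $\Lambda$ does not depend on $d$. We set $\rho=\delta/(2\Lambda)$ and assume that $d\leq\min(1,\rho/(2\Lambda))$.

Let $|y|=\rho$, and choose the sign so that $\pm y\cdot e\geq0$. Then
$$|y\mp\delta e|\leq(\delta^2+\rho^2)^{1/2}\leq\delta+\frac{\rho^2}{2\delta},$$
and therefore
$$\Lambda\dist(y,\Ob_\delta)\leq\Lambda\Big(\frac{\rho^2}{2\delta}+\frac d2\Big)\leq\frac\rho2 .$$
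Taking $G=B(0,\rho)$ in Definition \ref{def_shelter}, we see that every $x\in\Gamma$ with $|x|<\rho/2$ is sheltered.

Now let $x'\in\partial\Ob_i$, and let $\nu_i(x')$ be the outward normal of $\Ob_i$. Since $0\in\overline{\Ob_i}$, convexity gives $x'\cdot\nu_i(x')\geq0$. If equality holds, the segment $[0,x']$ lies in $\partial\Ob_i$, so $x'=0$. By compactness there is $c_2>0$, independent of $d$, such that $x'\cdot\nu_i(x')\geq c_2$ when $|x'|\geq\rho/4$. A point $x\in\Gamma$ with $|x|\geq\rho/2$ has the form $x'\pm de/2$ for such an $x'$. Hence $x\cdot\nu(x)\geq c_2-d/2$, which is positive if $d<2c_2$. So \eqref{hyp} holds for all small $d$. \qed

\begin{rem}
Adding components to an obstacle can only enlarge $\Ob_\delta$. So the conclusion remains true if an arbitrary obstacle is inserted between the two bodies, inside $B(0,\rho/2)$ and without touching them.
\end{rem}

\subsection{Proof of Theorem \ref{thm_res}}
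Take $R=4$ and $\delta=1/2$, so that $\Lambda=72$. Put
$$\alpha=\frac1{200},\qquad\beta=\arcsin\frac14,\qquad\rho=\frac{\sqrt{15}}2 .$$
If $|z|=2$, the ball $B(z,1/2)$ lies in the shell $3/2<|x|<5/2$ and in the cone $\angle(x,z)<\beta$. By (i), it is contained in $\Ob$ when $\angle(z,e)\geq\alpha+\beta$. Moreover, it contains every point $y$ with $|y|=\rho$ and $\angle(y,z)<\beta$.

It follows that $\Ob_\delta$ contains all the points $y$ with $|y|=\rho$ and $\angle(y,e)>\alpha$. Hence, for every $y$ with $|y|=\rho$,
$$\Lambda\dist(y,\Ob_\delta)\leq72\rho\alpha<0.72<\rho-1 .$$
Taking $G=B(0,\rho)$, we see that every $x\in\Gamma$ with $|x|<1$ is sheltered. Together with (ii), this gives \eqref{hyp}. \qed

\appendix
\section{Proof of Lemma \ref{lem_upper}}\label{app}

Assume first that $\im\lambda\geq1$. Then $\dist(\lambda^2,[0,\infty[)\geq1$, so $(-\Delta_\Omega-\lambda^2)^{-1}$ has norm at most $1$ on $L^2(\Omega)$. In $\Omega$ we have
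$$w_f=\chi u_f+(-\Delta_\Omega-\lambda^2)^{-1}[\Delta,\chi]u_f .$$
Elliptic regularity and the trace theorem give
$$\|\varphi_f\|_{L^2(\Gamma)}\leq C|\lambda|^3\|u_f\|_{L^2(B(0,2R))}.$$
The expansion \eqref{eq_exp} remains valid with $\sigma=-i\lambda$. Also $|i_l(t)|\leq i_l(|t|)$ for complex $t$, because the Taylor coefficients of $i_l$ are nonnegative. So if $f$ is orthogonal to the harmonics of degree less than $l$, then \eqref{eq_S} and \eqref{eq_bessel} give
$$\|(S(\lambda)-I)f\|\leq2^{-l}e^{C|\lambda|}\|f\| .$$
The singular values of $S(\lambda)-I$ of index larger than $l^2$ are thus at most $2^{-l}e^{C|\lambda|}$. By Weyl's inequality,
$$\log|s(\lambda)|\leq\sum_{l\geq0}(2l+1)\log\big(1+2^{-l}e^{C|\lambda|}\big)\leq C|\lambda|^3 .$$

By symmetry and compactness, it remains to treat the half-strip $\re\lambda\geq2$, $0\leq\im\lambda\leq1$. There $\re(\lambda^3)\geq(\re\lambda)^3/4$. Since $|s|=1$ on $\R$, the function $s(\lambda)e^{-C\lambda^3}$ is bounded on the boundary of the half-strip if $C$ is large. By Proposition \ref{prop_known}(1) and the minimum modulus theorem \cite{Le80}, there are $p>0$ and radii $\rho_k\to\infty$ such that $\log|s(\lambda)|\leq\rho_k^p$ for $|\lambda|=\rho_k$. The Phragm\'en--Lindel\"of principle then shows that $s(\lambda)e^{-C\lambda^3}$ is bounded in the half-strip. \qed

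\begin{thebibliography}{DZ19}

\bibitem[Be74]{Be74} J.~T. Beale, \emph{Purely imaginary scattering frequencies for exterior domains}, Duke Math. J. 41 (1974), 607--637.

\bibitem[Ch05]{Ch05} T.~Christiansen, \emph{Several complex variables and the distribution of resonances in potential scattering}, Comm. Math. Phys. 259 (2005), 711--728.

\bibitem[Ch17]{Ch17} T.~J. Christiansen, \emph{Lower bounds for resonance counting functions for obstacle scattering in even dimensions}, Amer. J. Math. 139 (2017), 617--640.

\bibitem[CH05]{CH05} T.~Christiansen and P.~D. Hislop, \emph{The resonance counting function for Schr\"odinger operators with generic potentials}, Math. Res. Lett. 12 (2005), 821--826.

\bibitem[Cu26]{Cu26} T.~Cunningham, \emph{Schr\"odinger operators with generic potentials achieve maximal resonance density}, arXiv:2606.09358 (2026).

\bibitem[DV14]{DV14} T.-C. Dinh and D.-V. Vu, \emph{Asymptotic number of scattering resonances for generic Schr\"odinger operators}, Comm. Math. Phys. 326 (2014), 185--208.

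\bibitem[DZ19]{DZ19} S.~Dyatlov and M.~Zworski, \emph{Mathematical theory of scattering resonances}, Graduate Studies in Mathematics 200, American Mathematical Society, 2019.

\bibitem[Ge88]{Ge88} C.~G\'erard, \emph{Asymptotique des p\^oles de la matrice de scattering pour deux obstacles strictement convexes}, M\'em. Soc. Math. France 31 (1988).

\bibitem[Ik83]{Ik83} M.~Ikawa, \emph{On the poles of the scattering matrix for two strictly convex obstacles}, J. Math. Kyoto Univ. 23 (1983), 127--194.

\bibitem[Ka76]{Ka76} T.~Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, 1976.

\bibitem[LP67]{LP67} P.~D. Lax and R.~S. Phillips, \emph{Scattering theory}, Academic Press, 1967.

\bibitem[LP69]{LP69} P.~D. Lax and R.~S. Phillips, \emph{Decaying modes for the wave equation in the exterior of an obstacle}, Comm. Pure Appl. Math. 22 (1969), 737--787.

\bibitem[Le80]{Le80} B.~Ja. Levin, \emph{Distribution of zeros of entire functions}, revised edition, American Mathematical Society, 1980.

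\bibitem[Me84]{Me84} R.~B. Melrose, \emph{Polynomial bound on the distribution of poles in scattering by an obstacle}, Journ\'ees \'Equations aux d\'eriv\'ees partielles, Saint-Jean-de-Monts, 1984.

\bibitem[Me88]{Me88} R.~B. Melrose, \emph{Weyl asymptotics for the phase in obstacle scattering}, Comm. Partial Differential Equations 13 (1988), 1431--1439.

\bibitem[PZ99]{PZ99} V.~Petkov and M.~Zworski, \emph{Breit--Wigner approximation and the distribution of resonances}, Comm. Math. Phys. 204 (1999), 329--351.

\bibitem[SZ93]{SZ93} J.~Sj\"ostrand and M.~Zworski, \emph{Lower bounds on the number of scattering poles}, Comm. Partial Differential Equations 18 (1993), 847--857.

\bibitem[St99]{St99} P.~Stefanov, \emph{Quasimodes and resonances: sharp lower bounds}, Duke Math. J. 99 (1999), 75--92.

\bibitem[St06]{St06} P.~Stefanov, \emph{Sharp upper bounds on the number of the scattering poles}, J. Funct. Anal. 231 (2006), 111--142.

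\bibitem[Va97]{Va97} A.~Vasy, \emph{Scattering poles for negative potentials}, Comm. Partial Differential Equations 22 (1997), 185--194.

\bibitem[Zw97]{Zw97} M.~Zworski, \emph{Poisson formulae for resonances}, S\'eminaire \'Equations aux d\'eriv\'ees partielles 1996--1997, \'Ecole Polytechnique, Expos\'e XIII.

\bibitem[Zw17]{Zw17} M.~Zworski, \emph{Mathematical study of scattering resonances}, Bull. Math. Sci. 7 (2017), 1--85.

\end{thebibliography}

\end{document}
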